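# Ornstein's theorem with a prescribed coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let ρ be the joint law of a pair (ξ, η) with values in standard Borel spaces. We prove that the corresponding Bernoulli shifts admit an isomorphism whose input and output letters have joint law exactly ρ if and only if H(ξ|η) = H(η|ξ). They admit such a factor map if and only if H(ξ|η) ≥ H(η|ξ). For finite alphabets we determine exactly when the isomorphism can be finitary. In particular, two Bernoulli shifts of equal entropy, one stochastically dominating the other, are isomorphic by a monotone finitary map. In contrast, the monotone Sinai theorem fails for general ergodic sources, however large the entropy gap. These results answer the five questions of Quas and Soo.

## 1. Introduction

Write $B(p)$ for the Bernoulli shift with measure $p^{\mathbb Z}$. A *factor map* $\phi:B(p)\to B(q)$ is a measurable shift-commuting map carrying $p^{\mathbb Z}$ to $q^{\mathbb Z}$. It is *unilateral* if $\phi(x)_0$ depends only on $x_{\le0}$; reversing time gives the convention of [14]. For alphabets of integers, it is *monotone* if $\phi(x)_0\le x_0$.

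For countable alphabets, $\phi$ is *finitary* if almost surely some finite window $x_{[-n,n]}$ determines $\phi(x)_0$. The least such $n$ is the *coding radius*. A finitary isomorphism must be finitary in both directions. Logarithms are to base 2.

### Previous results

Sinai [15] constructed factor maps when $H(p)\ge H(q)$, and Ornstein [13] constructed isomorphisms when $H(p)=H(q)$. Keane and Smorodinsky [9] obtained finitary versions, and del Junco [5] obtained unilateral finitary versions. When $H(p)>H(q)$, the coding radius can have exponential tails [8]. Nicoara and Popa [12] recently constructed isomorphisms preserving the finite-permutation relation. None of these results prescribes how $\phi(x)_0$ is related to $x_0$.

Ball and Lyons asked for monotone factor maps when $p$ stochastically dominates $q$. The best results known to me, all for finite alphabets, are these.

- Ball [2] found finitary monotone factor maps in special cases with $H(p)>H(q)$, such as binary $q$.
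- Quas and Soo [14] found monotone factor maps whenever $H(p)>H(q)$. They also treated an arbitrary relation supporting a coupling of $p$ and $q$. Their construction is neither finitary nor unilateral.
- Soo [16] found a monotone isomorphism between $B(1-t,t)$ and $B(t,1-t)$ for $t>1/2$. He left the general equal-entropy case open, even for factor maps.

Quas and Soo asked five questions.

1. Does their theorem hold at equal entropy, and can the map then be an isomorphism?
2. Does it hold for every ergodic source?
3. If an ergodic process dominates one of its factors, is that factor a monotone factor?
4. Can the map be finitary?
5. Can it be unilateral?

### New results

Let $A,B$ be standard Borel spaces. Let $(\xi,\eta)$ have law $\rho$ on $A\times B$, with marginals $p,q$. A factor map $\phi:B(p)\to B(q)$ **realizes** $\rho$ if $(x_0,\phi(x)_0)$ has law $\rho$.

We define $H(\xi|\eta)\in[0,\infty]$ as the supremum of $H(\alpha(\xi)|\eta)$ over finite partitions $\alpha$. Equivalently, it is the mean Shannon entropy of the conditional law, where a law that is not purely atomic has infinite entropy.

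**Theorem 1.**

(a) The law $\rho$ is realized by a factor map if and only if $H(\xi|\eta)\ge H(\eta|\xi)$. If also $H(\eta|\xi)<\infty$, the map can be unilateral.

(b) The law $\rho$ is realized by an isomorphism if and only if $H(\xi|\eta)=H(\eta|\xi)$.

Ornstein's theorem is the case $\rho=p\times q$. When $H(p)=H(q)<\infty$, part (b) says that *every* coupling of $p$ and $q$ is realized by an isomorphism. Part (a) includes the countable-alphabet case left open in [14], for targets of finite entropy.

At infinite entropy the criterion depends on the coupling. For example, let $\zeta$ be uniform on $\mathbb R/\mathbb Z$. The law of $(2\zeta,3\zeta)$ is realized by a factor map but by no isomorphism.

For finite alphabets we discard letters of mass zero. Call $a\in A$ **hidden** if $\rho(a|b)<1$ for every $b\in B$. Define hidden letters of $B$ symmetrically.

**Theorem 2.** Let $A,B$ be finite, and suppose $\rho$ is not carried by the graph of a bijection.

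(a) If $H(p)>H(q)$, then $\rho$ is realized by a finitary factor map if and only if $A$ has a hidden letter. The map can then be unilateral, with exponential tails for the coding radius.

(b) If $H(p)=H(q)$, then $\rho$ is realized by a finitary isomorphism if and only if both $A$ and $B$ have hidden letters.

**Corollary 3.** Let $p,q$ be finitely supported laws on the integers, with $p$ stochastically dominating $q$.

- If $H(p)=H(q)$, there is a monotone finitary isomorphism $B(p)\to B(q)$.
- If $H(p)>H(q)$, there is a monotone, unilateral, finitary factor map with exponential tails.

**Theorem 4.** There are finite-valued ergodic processes of arbitrarily large entropy that stochastically dominate the fair-coin process on $\{0,1\}$ but have no monotone factor map onto it.

Thus Questions 1, 4 and 5 have positive answers, and Question 2 has a negative answer. So does Question 3, because by Sinai's theorem the fair-coin process is a factor of every ergodic process of entropy at least 1.

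### Sources of the methods

Theorem 1 uses the Baire category method of Burton and Rothstein [4] and a version of Ball's alternating construction, as in [14]. We combine these with privacy amplification [3], passing the extracted randomness from block to block as in block-Markov coding.

The "stack step" of Section 4 is a form of bits-back coding [6] and is related to del Junco's star-coupling. Section 5 develops the idea of Soo and Wilkens [17] of finding equiprobable input words with the same output. It also uses Meshalkin's bracket matching [11]. The counterexample is inspired by group testing and by secret-key agreement [10].

We do not use the theorems of Ornstein or of Keane and Smorodinsky.

## 2. Proof of Theorem 1

An *$n$-coupling* is a law of $(x,y)\in A^n\times B^n$ such that $x\sim p^n$, $y\sim q^n$, and $(x_i,y_i)\sim\rho$ for every $i$. A coupling of finite or infinite sequences is *causal* if $x_{>i}$ is independent of $(x_{\le i},y_{\le i})$ for every $i$.

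Suppose $H(\xi|\eta)<\infty$, and let $\sigma$ be an $n$-coupling. Each $x_i$ is almost surely an atom of $\rho(\cdot|y_i)$. Hence the relative entropy satisfies
$$\mathrm{KL}(\sigma\|\rho^n)=\mathbb E\log\frac{\sigma(x|y)}{\prod_i\rho(x_i|y_i)}=nH(\xi|\eta)-H(x|y).\tag{1}$$
The symmetric identity holds if $H(\eta|\xi)<\infty$.

### 2.1 Necessity

Let $Y=\phi(X)$ realize $\rho$. We may assume $H(\xi|\eta)<\infty$. Let $\beta$ be a finite partition of $B$. Replacing each $Y_i$ by $\beta(Y_i)$ cannot increase relative entropy. So (1) and its symmetric form give
$$nH(\beta(\eta)|\xi)-H\big(\beta(Y_1),\dots,\beta(Y_n)\mid X_1,\dots,X_n\big)\le nH(\xi|\eta).$$
The subtracted term is $o(n)$, because $\beta(Y_0)$ is a function of $X$. Divide by $n$, let $n\to\infty$, and take the supremum over $\beta$. This gives $H(\eta|\xi)\le H(\xi|\eta)$. For an isomorphism, apply the same argument to $\phi^{-1}$ as well.

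### 2.2 Recycling randomness

**Lemma 5.** Let $(x,y)$ have law $\sigma$, a $k$-coupling with $H(x|y)>0$. Let $\chi$ be a measurable function on $B^k$ such that $H(\chi(y)|x)$ is finite and at most $H(x|y)$. For every $\delta>0$ there are arbitrarily large $M$ and $kM$-couplings $\tau$ with the following properties.

1. Each of the $M$ consecutive $k$-blocks has law $\sigma$.
2. The $\chi$-values of the $M$ output blocks can be guessed from the whole input word, with average error probability less than $\delta$.
3. If $\sigma$ is causal and $\chi$ is the identity, then $\tau$ is causal.

*Proof.* Fix an integer $r>4/\delta$, and put $N_i=(2r-i)N$ for $0\le i\le r$. Choose
$$0<h_1<H(x|y),\qquad h_2>H(\chi(y)|x),\qquad \big(1-\tfrac1{2r}\big)h_2<h_1 .$$
Set $d_i=\lfloor N_ih_1\rfloor$. For large $N$ we have $d_i\ge N_{i+1}h_2$. We need two facts about $(x^i,y^i)\sim\sigma^{N_i}$ as $N\to\infty$.

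*Extraction.* On an extended probability space there is a uniform $K_i\in\{0,1\}^{d_i}$ that is exactly independent of $y^i$ and equals a function of $x^i$ with probability $1-o(1)$.

To see this, choose a finite partition $\alpha$ and a number $h$ with $H(\alpha(x)|y)>h>h_1$. Given $y^i$, call an $\alpha$-name *light* if its conditional probability is at most $2^{-N_ih}$. By the law of large numbers, the name of $x^i$ is light with probability $1-o(1)$.

Let $F$ be a uniformly random map from names to $\{0,1\}^{d_i}$. For fixed $y^i$, the light mass sent to any given string has variance at most $2^{-d_i-N_ih}$. So the image of the light mass has expected $\ell^1$-distance at most $2^{(d_i-N_ih)/2}=o(1)$ from a constant vector.

Fix an $F$ that is at least this good on average over $y^i$. Conditionally on $y^i$, couple the value of $F$ on the name of $x^i$ optimally with a uniform string $K_i$.

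*Simulation.* Let $U$ be uniform on $[0,1)$ and independent of $x^i$. We can generate $y^i$ from $x^i$, $U$ and fresh randomness so that, for $i\ge1$, its $\chi$-name is determined with probability $1-o(1)$ by $x^i$ and the first $d_{i-1}$ binary digits of $U$.

Indeed, the conditional law of the $\chi$-name given $x^i$ is purely atomic. Partition $[0,1)$ into intervals of the corresponding lengths and select the name using $U$. Then sample $y^i$ given $x^i$ and the name. Fix $h'$ with $H(\chi(y)|x)<h'<h_2$. With probability $1-o(1)$ the selected interval has length at least $2^{-N_ih'}$. Hence, with probability $1-o(1)$, $U$ is farther than $2^{-d_{i-1}}$ from its endpoints.

In case 3, choose the intervals by successive subdivision, one output letter at a time. By causality of $\sigma$, the first $j$ output letters then depend only on $U$ and the first $j$ input letters.

*The chain.* Take independent inputs $x^0,\dots,x^r$ and an independent uniform $U_0$. At stage $i$:

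- simulate $y^i$ from $(x^i,U_i)$;
- sample $K_i$ from its conditional law given $(x^i,y^i)$;
- let the digits of $U_{i+1}$ be $K_i$ followed by fresh fair bits.

Suppose $U_i$ is uniform and independent of $(y^0,\dots,y^{i-1})$. Then $(x^i,y^i,K_i)$ has the intended law and is independent of $(y^0,\dots,y^{i-1})$. Since $K_i$ is independent of $y^i$, the same supposition holds for $U_{i+1}$. By induction the $y^i$ are independent. So the concatenation is a $kM$-coupling with $M=\sum_iN_i$, and it has properties 1 and 3.

For $i\ge1$, the $\chi$-name of $y^i$ can be guessed from $(x^{i-1},x^i)$ with error probability $o(1)$. Stage 0 occupies a fraction less than $2/r<\delta/2$ of the word. This proves property 2. ∎

### 2.3 A parsing rule

Fix a length $L$ and a set $E\subset A$ with $0<p(E)<1$. Divide the sites into *waiting sites* and *blocks* of length $L$ as follows.

- A waiting site with input outside $E$ is followed by another waiting site.
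- A waiting site with input in $E$ is followed by a block.
- A block is followed by a waiting site.

After $L$ consecutive inputs outside $E$, the next site is a waiting site, whatever the initial phase. So almost every bi-infinite input has a unique parsing, and the status of each site is determined by the earlier inputs. Waiting sites have density at most $1/(Lp(E))$.

Given an $L$-coupling $\tau$, generate outputs using $\rho$ at waiting sites and $\tau$ on blocks, conditionally independently given the input. Call the resulting stationary law $\tau^*$.

The type of each segment is decided before its contents are drawn. Hence the outputs are i.i.d. with law $q$, each site has law $\rho$, and a block has law $\tau$ conditionally on its position. To verify this, start the process at time $-n$ and let $n\to\infty$. In the same way, $\tau^*$ is causal if $\tau$ is.

### 2.4 Sufficiency

Assume $H(\xi|\eta)\ge H(\eta|\xi)$. If $H(\xi|\eta)=0$, then $\rho$ is carried by a bijection, which we apply at every site. So assume $H(\xi|\eta)>0$. In particular, $p$ is not a point mass.

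By Borel embedding we may take $A$ and $B$ to be Cantor spaces. Let $\mathcal J$ be the set of stationary couplings of $p^{\mathbb Z}$ and $q^{\mathbb Z}$ with one-site law $\rho$. Let $\mathcal J_c$ be the subset of causal ones. Both sets are weakly compact and contain $\rho^{\mathbb Z}$.

For a finite clopen partition $\beta$ of $B$, let $O(\beta,\varepsilon)$ be the set of $\lambda\in\mathcal J$ such that
$$\lambda\big(\beta(Y_0)\ne g(X)\big)<\varepsilon\quad\text{for some measurable }g .$$
One may take $g$ continuous, so this set is open. We claim that it is dense in $\mathcal J$. If $H(\eta|\xi)<\infty$, we also claim that its intersection with $\mathcal J_c$ is dense in $\mathcal J_c$.

Given $\lambda$, let $\sigma$ be the product of its marginal on $k-1$ consecutive sites with one copy of $\rho$. For $(x,y)\sim\sigma$ we have $H(x|y)\ge H(\xi|\eta)>0$. We also have $H(x|y)\ge H(y|x)$. This is immediate if $H(\xi|\eta)=\infty$. Otherwise (1) and its symmetric form give
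$$H(x|y)-H(y|x)=k\big(H(\xi|\eta)-H(\eta|\xi)\big)\ge0.$$

Apply Lemma 5 with $\chi$ the $\beta$-name, or with $\chi$ the identity in the causal case. Form $\tau^*$ with $L=kM$. On the sites $[-m,m]$, its total variation distance from $\lambda$ is at most
$$\frac{2m+2}{k}+\frac1{Lp(E)} .$$
Under $\tau^*$, the value $\beta(Y_0)$ can be guessed from $X$ with error probability at most $\delta+1/(Lp(E))$. Both density claims follow.

By Baire's theorem, some $\lambda$ lies in all the countably many sets $O(\beta,1/n)$. Under $\lambda$, $Y_0$ is a function of $X$, so we have a factor map realizing $\rho$. If $\lambda$ is causal, this function depends only on $X_{\le0}$.

If the two conditional entropies are equal, the sets obtained by exchanging the roles of $X$ and $Y$ are also open and dense in $\mathcal J$. A point of the total intersection is the graph of an isomorphism. ∎

## 3. The obstruction, and the monotone case

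**Necessity in Theorem 2.** Suppose $A$ has no hidden letter. For each $a$ choose $b(a)$ with $\rho(a|b(a))=1$. Suppose a finitary map $\phi$ realizes $\rho$, and let $\rho(a,b)>0$.

There is a word $w$ on some interval $[-n,n]$, with $w_0=a$, that forces $\phi(x)_0=b$. The event that $\phi(x)_i=b(w_i)$ for all $|i|\le n$ has positive probability, and it forces $x_{[-n,n]}=w$. Hence $b=b(a)$. So $\rho$ is carried by the bijection $a\mapsto b(a)$, which was excluded. For part (b), apply this to $\phi^{-1}$ as well. ∎

For example, let $\xi$ be a fair bit, and let $\eta$ be $\xi$ erased with probability $0.9$. Then $H(p)>H(q)$, and $\rho$ is the only coupling carried by its support. No finitary factor map respects this support. So the theorem of [14] for general relations has no unconditional finitary version.

**Proof of Corollary 3 from Theorem 2.** Take a monotone coupling $\rho$ of maximal support. Suppose $A$ has no hidden letter, and define $b(a)$ as above.

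Suppose some $b$ satisfies $\rho(a,b)>0$ and $\rho(a',b)>0$ with $a<a'$. Move a little mass from $(a,b(a))$ and $(a',b)$ to $(a,b)$ and $(a',b(a))$. The coupling remains monotone and its support grows, a contradiction.

Thus $\xi$ is a function of $\eta$. Since $H(p)\ge H(q)$, the entropies are equal and $\rho$ is carried by a bijection. This bijection gives the required map. At equal entropy the same reasoning applies if $B$ has no hidden letter. Theorem 2 covers all remaining cases. ∎

## 4. Proof of Theorem 2(a)

### The stack step

Let $\sigma$ be a coupling of laws $P,Q$ on countable sets. For each $x$, partition $[0,1)$ into intervals $I_{x,y}$ of length $\sigma(y|x)$. For each $y$, partition $[0,1)$ into intervals $J_{x,y}$ of length $\sigma(x|y)$.

The *stack step* takes a state $u\in[0,1)$ and an input $x$. It outputs the $y$ for which $u\in I_{x,y}$. The new state $u'$ is the image of $u$ under the increasing affine map $I_{x,y}\to J_{x,y}$, which has slope $P(x)/Q(y)$.

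The map $(u,x)\mapsto(y,u')$ is a bijection carrying $\mathrm{Leb}\times P$ to $Q\times\mathrm{Leb}$. Under these measures $(x,y)$ has law $\sigma$.

### The machine

Let $a$ be hidden, and put $\gamma=\max_b\rho(a|b)<1$. We will choose a dyadic interval $D$, then $k$ with $\gamma^k\le|D|$, and then an integer $T$. Parse the input as in Section 2.3, with $E=\{a\}$ and $L=k+T$. The machine makes three kinds of steps.

- **Waiting step.** At a waiting site, choose the output as in the stack step for $\rho$, but map $I_{x,y}$ affinely onto all of $[0,1)$.
- **Reset step.** On the first $k$ sites of a block, make one stack step for $\rho^k$. Order the $I$-intervals lexicographically, and put $J_{a^k,y}$ leftmost. Then add $\min D$ to the state modulo 1.
- **Ordinary step.** At each of the other $T$ sites of a block, make a stack step for $\rho$.

Each output depends only on the initial state and the inputs up to that site. A reset step with input $a^k$ sends every state into $D$.

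Start the machine with an independent uniform state. By induction, the state between steps is uniform and independent of the past outputs and of the parsing so far. For a waiting step, this holds because the new state is independent of $(x,y)$. Therefore the outputs are i.i.d. with law $q$, and every site has law $\rho$.

### Trials

A *trial* begins just after a reset step. We measure time from its start. It follows all the states in $D$ under the same inputs. It *fails at time $t$* if the step starting at $t$ is the first in which these states do not all use the same affine branch. This event depends only on the inputs.

To estimate its probability, run the machine from the same phase with a state $U_0$ uniform on $[0,1)$. At a step boundary $t$, let $2^{-S_t}$ be the product of the slopes used so far. Then
$$S_t\ge-\sum_{i\le t}\log p(x_i)+\sum_{i\le t}\log q(y_i)-CW_t ,$$
where $W_t$ counts waiting steps and $C$ depends only on $\rho$.

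Each sum has bounded i.i.d. terms. The variable $W_t$ is at most a sum of $\lfloor t/T\rfloor$ independent geometric variables of parameter $p(a)$. Put $c=(H(p)-H(q))/2$. By Chernoff's bound, the probability that $t$ is a step boundary with $S_t<ct$ decays exponentially in $t$. This bound is uniform in $D$, $k$ and all sufficiently large $T$.

If $U_0\in D$ and the trial fails at $t$, then $U_t$ is within $2^{-S_t}$ of one of finitely many breakpoints. Since $U_t$ is uniform,
$$\mathbb P(\text{the trial fails at }t)\le C_{D,k}\,e^{-c't},\tag{2}$$
with positive constants that do not depend on large $T$.

We now choose the parameters. For the machine that makes only ordinary steps, the same estimates and the Borel–Cantelli lemma give
$$\inf_t\,2^{S_t}\operatorname{dist}(U_t,\text{breakpoints})>0\quad\text{almost surely.}$$
Hence there is a dyadic interval $D$ that this machine never splits, with some probability $\pi>0$. Fix this $D$, and then $k$.

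The first $T$ steps of a trial are ordinary. By (2), for large $T$ a trial never fails with probability at least $\pi/2$. Fix such a $T$.

### Synchronization

Choose $a'\ne a$. Whatever happened earlier, the input word $(a')^La^{k+1}$ ends with a reset step that leaves the state in $D$.

Read the input from time $-n$. Wait for this word, run a trial, and repeat if the trial fails. The attempts are independent and their number is geometric. The waiting times and the finite failure times have exponential tails. So a trial that never fails starts before time 0, except with probability exponentially small in $n$.

On that event, every run of the machine started at or before $-n$ gives the same output at 0, regardless of its initial state and of the inputs before $-n$. This last property depends only on $x_{[-n,0]}$. Define $\phi(x)_0$ to be the common output.

The map $\phi$ is unilateral and finitary, with exponential tails. It is the almost sure limit of runs started at $-n$ with a uniform state. So it is a factor map onto $B(q)$ realizing $\rho$. ∎

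## 5. Proof of Theorem 2(b)

We first prove the theorem when every site carries two additional unconstrained fair bits. We then find such bits inside the original processes.

### 5.1 An isomorphism with spare bits

**Proposition 6.** Let $\sigma$ be a coupling of laws $P,Q$ on countable sets, with $H(P)=H(Q)<\infty$. Let $f$ be the law of a fair bit. There is a finitary isomorphism
$$B(P\times f\times f)\to B(Q\times f\times f),\qquad (x,\alpha,\kappa)\mapsto(y,\beta,\kappa),$$
such that $(x_0,y_0)$ has law $\sigma$.

*Proof.* Say that site $i$ has *class* $j\ge1$ if $\kappa_i=1$ and the preceding 1 of $\kappa$ is at $i-j$. Class $j$ has density $2^{-j-1}$.

We will choose integers $0=g_0<g_1<\cdots$ and $K_j>j$. Between consecutive sites of class $K_j$, divide the sites of class $j$ from left to right into *groups* of size $g_j$. Fewer than $g_j$ of them are left ungrouped. The groups are disjoint and are finitarily determined by $\kappa$.

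At time $n$, make a stack step for $\sigma$, reading $x_n$ and writing $y_n$. If $n$ is the last site of a group $G$, follow this by a *swap*: write the first $|G|$ binary digits of the state to $\beta_G$, and replace them by $\alpha_G$. At sites in no group, put $\beta_i=\alpha_i$.

Given $\kappa$, each operation is a measure-preserving bijection from a uniform state and fresh inputs to outputs and a uniform state. Runs started with a uniform state at different times therefore have consistent laws. They define a stationary two-sided process. Its inputs and its outputs each have the required product law, and $(x_0,y_0)\sim\sigma$. It remains to choose the parameters so that inputs and outputs determine each other finitarily.

Put $n_j=2^{j+3}g_j$ and $\delta_j=2^{-g_j/2}$. Let $E_j$ be the event that the following three conditions hold.

1. A group of class $j$ ends in $[-n_j,-1]$, and site 0 does not have class $\ge j$.
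2. For all $-n_j\le s<t\le0$, we have $\big|\sum_{s<i\le t}\log(P(x_i)/Q(y_i))\big|\le g_j/4$.
3. At each time in $[-n_j,0]$, the state before the stack step is farther than $\delta_j$ from the endpoints of its interval $I_{x,y}$. The state after the stack step is farther than $\delta_j$ from $2^{-g_{j-1}}\mathbb Z$.

Fix $j$ and $g_{j-1}$, and let $g_j\to\infty$.

With probability tending to one, $[-n_j,-1]$ contains at least $3g_j$ sites of class $j$. If $K_j$ is then chosen large enough, this interval very probably contains no site of class $K_j$. So condition 1 fails with probability at most $2^{-j}+o(1)$.

Condition 2 holds with probability $1-o(1)$, by the strong law of large numbers applied separately to $x$ and to $y$.

At a single time, the first requirement of condition 3 fails with probability at most
$$\mathbb E\min\Big(1,\frac{2\delta_j}{\sigma(y|x)}\Big)\le2\sqrt{\delta_j}+\mathbb P\big(-\log\sigma(y|x)>g_j/4\big)=o(1/g_j).$$
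Here we used $H(y|x)<\infty$. The second requirement fails with probability at most $2^{g_{j-1}+1}\delta_j$. A union bound shows that condition 3 holds with probability $1-o(1)$.

None of these bounds depends on later parameters. We can therefore choose the parameters successively so that $\mathbb P(E_j)\to1$.

On $E_j$, let $m$ be the last negative time at which a group of class $\ge j$ ends. After that swap, the first $g_j$ digits of the state are input bits. Take any other state with the same first $g_j$ digits, and feed it the same inputs. Later swaps up to time 0 have size at most $g_{j-1}$, so they act as translations on dyadic intervals of length $2^{-g_{j-1}}$. By conditions 2 and 3, the two states stay within $2^{-3g_j/4}<\delta_j$ of each other and use the same branches through time 0.

Thus, almost surely, there is an earlier swap such that *all* states with the digits it inserts produce the same outputs at time 0. Finitely many inputs certify this property. So the outputs are a finitary function of the inputs.

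The inverse operations have the same form, with $I$ and $J$ exchanged and with $\alpha$ and $\beta$ exchanged. Choose the parameters so that the mirror-image events on $[0,n_j]$ also have probability tending to one. Running backwards from a later swap then shows that the inverse is finitary. ∎

### 5.2 Creating unconstrained bits

Let $a\in A$ and $b\in B$ be hidden. Choose $\gamma<1$ that bounds all the conditional probabilities $\rho(a|\cdot)$ and $\rho(b|\cdot)$. There are letters $a'\ne a$, $b'\ne b$, $a_*$ and $b_*$ with
$$\rho(a,b_*),\ \rho(a',b_*),\ \rho(a_*,b),\ \rho(a_*,b')>0.$$
Both alphabets have at least two letters, so the support of $\rho$ contains two pairs that differ in both coordinates. Rename letters so that these pairs are $(0,0)$ and $(1,1)$. Let $\rho_{\min}$ be the least positive value of $\rho$.

**Windows and slots.** An *$A$-window* with parameters $(r,k)$ is an occurrence in $x$ of a word
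$$0^N\,1\,T\,0^r\,S\,1^N,\qquad N=|T|+r+k+2,$$
where $S\in A^k$ is arbitrary and $T$ is $(01)^r\,aa'\,(01)^r$ or $(01)^r\,a'a\,(01)^r$. We also write $S$ and $T$ for the corresponding sets of sites.

Two $A$-windows cannot overlap. The initial $0^N$ of the later one would cover either the first 1 of the earlier one or part of its final $1^N$.

An $A$-window is an *$A$-slot* if $S=a^k$. The two central sites of $T$ are its *pair*. Its *bit* records whether they read $aa'$ or $a'a$. Define $B$-windows and $B$-slots in $y$ symmetrically.

We use parameters $(1,k_B)$ for $B$-windows, and write $\ell$ for their length. We use parameters $(\ell,k_A)$ for $A$-windows.

**Markers.** Let $w=0^M1^M$, with $M$ larger than both window lengths. Occurrences of $w$ do not overlap. Within one sequence, no window meets an occurrence of $w$. Indeed, a window contains $10$, so it cannot lie inside $w$. It cannot end in the initial $0^M$ or begin in the final $1^M$.

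Cut the process $\rho^{\mathbb Z}$ after each simultaneous occurrence of $w$ in both coordinates. The pieces are i.i.d. Their law is $\pi_0(x,y)=\prod_i\rho(x_i,y_i)$ on the set of *admissible* pairs of words, namely those whose only simultaneous occurrence of $w$ is at the end.

**Lemma 7.** One can choose $k_B$ and $k_A$ so that, for every $M$ as above, there is a law $\pi$ on admissible pairs with the following properties.

1. The law of $x$, the law of $y$, and the expected number of occurrences of each letter of $A\times B$ are the same as under $\pi_0$.
2. Almost surely $y=b_*b_*$ on the pair of every $A$-slot, $x=a_*a_*$ on the pair of every $B$-slot, and all these pairs are disjoint.

*Proof.* We use the following operation twice. Given a law on admissible pairs, condition on

- the length and the positions of the $A$-windows,
- $x$ outside the $S$-parts of these windows, and
- $y$ outside their $T$-parts.

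Changing the remaining words $x_S$ and $y_T$ affects neither the positions of the $A$-windows nor admissibility. Suppose that all these words are conditionally independent, and that in each window the conditional probabilities satisfy
$$\mathbb P(x_S=a^k)\le\mathbb P(y_T=G),\qquad G=(01)^r\,b_*b_*\,(01)^r.\tag{3}$$
Independently in each window, recouple $x_S$ and $y_T$, keeping their marginals, so that $x_S=a^k$ implies $y_T=G$.

This preserves the conditional laws of $x$, of $y$, and of each $(x_i,y_i)$. So it preserves the quantities in property 1. The new law is absolutely continuous with respect to the old one.

*First application.* Apply the operation to $\pi_0$ with the roles of $A$ and $B$ exchanged. The conditional law is a product over sites. The left side of (3) is at most $\gamma^{k_B}$, and the right side is at least $\rho_{\min}^6$. So (3) holds for large $k_B$.

Use the same recoupling rule in all windows. The resulting law is
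$$\pi_1=\pi_0\prod_{B\text{-windows}}\psi ,$$
where $\psi\ge0$ is a fixed function of the letters of $x$ and $y$ on the $S$- and $T$-parts of a $B$-window. Under $\pi_1$, we have $x=a_*a_*$ on the pair of every $B$-slot.

*Second application.* Apply the operation as stated to $\pi_1$. The $S$- and $T$-parts of $A$-windows are separated from one another by at least $\ell$ sites. So no $B$-window can meet two of them, and conditional independence holds. We check (3).

The positions of the $B$-windows meeting $S$ are fixed by the conditioning. More than half of each $B$-window lies outside its own $S$- and $T$-parts. So there are at least $k_A/2-\ell$ sites of $S$ whose $x$-letters enter no factor $\psi$. These letters are conditionally independent with laws $\rho(\cdot|y_i)$. Hence the left side of (3) is at most $\gamma^{k_A/2-\ell}$.

If $y_T=G$, then no $B$-window meets $T$. Indeed, since $|T|>\ell$, such a window would begin or end in $T$. This is impossible, because $G$ begins with 0, ends with 1, and has no constant run longer than 3.

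Consequently the unnormalized conditional weight of $y_T=G$ is at least $\rho_{\min}^{|T|}$. The total weight of all values of $y_T$ is at most $\max(1,\sup\psi)^{|T|}$. So the right side of (3) has a positive lower bound that does not depend on $k_A$ or $M$. Thus (3) holds for large $k_A$.

Let $\pi$ be the resulting law. The condition on $B$-slots persists because $\pi\ll\pi_1$. Every $A$-slot has $y_T=G$, which gives the rest of property 2. ∎

### 5.3 Recoding into pieces

Let $X\sim p^{\mathbb Z}$. Obtain $X^\circ$ by changing the pair of every $A$-slot to $aa'$. Given $X^\circ$, the erased bits are independent and fair. Cut $X^\circ$ after each occurrence of $w$, and call the resulting i.i.d. words *gaps*.

Let $n(\Gamma)$ be the number of slots in a gap $\Gamma$. Its mean is the density of slots divided by the density of $w$. Choose $M$ so that this mean, and its analogue for $B$, are at least 4. The gap law has infinitely many atoms, with masses tending to zero. A greedy choice therefore gives a function $m(\Gamma)\in\{0,1,2,\dots\}$ with $\mathbb Em=\mathbb En-4$.

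We make three finitarily invertible, shift-commuting changes of description.

**Step 1: move the bits.** For each gap write $n(\Gamma)$ opening brackets, followed by $4+m(\Gamma)$ closing brackets. The random walk with increments $n-4-m$ has mean zero and so is recurrent. Hence every bracket is matched. Move each bit from its opening bracket to the matching closing bracket. Each gap now carries $4+m(\Gamma)$ conditionally independent fair bits.

**Step 2: produce geometric variables.** The law $\mathbb P(Z=j)=2^{-j}$, $j\ge1$, has entropy 2. Apply Proposition 6 along the sequence of gaps, with the product coupling of two fair bits and $Z$. This converts the first four bits of the gaps into i.i.d. triples $(Z,\alpha,\kappa)$ with independent coordinates, where $\alpha$ and $\kappa$ are fair bits.

**Step 3: select cuts.** Put
$$\theta=\rho^{2M}(w,w)/p^{2M}(w)\in(0,1].$$
Using a binary expansion of $\theta$, choose a set $\Theta$ with $\mathbb P(Z\in\Theta)=\theta$. Group the gaps into *pieces* by cutting after each gap with $Z\in\Theta$.

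Under $\rho^{\mathbb Z}$, given the first coordinate, its occurrences of $w$ are simultaneous occurrences independently with probability $\theta$. So the word underlying one of our pieces has the law of $x^\circ$ under $\pi_0$. By Lemma 7, this is also its law under $\pi$.

Set aside the bits $(\alpha,\kappa)$ of the last gap in each piece. Let $\hat x$ consist of the word $x^\circ$ and all the other data carried by the piece. We have finitarily identified $B(p)$ with the stationary concatenation of i.i.d. triples $(\hat x,\alpha,\kappa)$, whose three coordinates are independent.

Abramov's formula [1] says that inducing an ergodic system on a set divides its entropy by the measure of that set. Inducing on the cuts gives
$$H(\hat x)+2=\Lambda H(p),$$
where $\Lambda<\infty$ is the mean length under $\pi_0$. The same construction for $B(q)$ gives pieces $\hat y$ with $H(\hat y)+2=\Lambda H(q)$. Hence $H(\hat x)=H(\hat y)<\infty$.

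### 5.4 Conclusion

Couple $\hat x$ and $\hat y$ as follows. Draw $(x,y)\sim\pi$ and pass to $(x^\circ,y^\circ)$. Then add the other data on each side independently, according to its conditional law. Coupled pieces have equal length.

Apply Proposition 6 to this coupling. The resulting finitary isomorphism of piece sequences preserves lengths, so it gives a finitary isomorphism of their stationary concatenations. Composing with the recodings of Section 5.3, we obtain a finitary isomorphism $\phi:B(p)\to B(q)$.

Under $\phi$, the pair $(x^\circ,y^\circ)$ in a piece has the same law as under $\pi$. The slot bits may be coupled differently. However, by Lemma 7(2), changing a slot bit only exchanges two adjacent letters of the word $((x_i,y_i))_i$.

So the expected number of occurrences of any $e\in A\times B$ in a piece is the same as under $\pi$. By Lemma 7(1), it equals the value under $\pi_0$, which is $\Lambda\rho(e)$. Dividing by the mean length $\Lambda$ shows that $\phi$ realizes $\rho$. ∎

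## 6. Proof of Theorem 4

We build $X\ge Y$ from a fair-coin process $Y$ by asking a hierarchy of questions about $Y$. Any fair-coin process below $X$ will be forced to give the same answers. The answers determine certain spins up to a global flip, and $X$ is invariant under that flip.

### 6.1 The construction

A uniform point $\omega$ of the dyadic odometer determines nested partitions of $\mathbb Z$ into intervals of length $2^k$. For $k\ge k_0$, call these intervals the *nodes* of level $k$. Join each node to its parent by an edge. Put $m_k=\lceil2\log k\rceil$, and put $m(e)=m_k$ for an edge $e$ between levels $k$ and $k+1$.

A node $v$ of level $k$ has one *spin coordinate* $*$. It also has coordinates $(e,i)$, for each incident edge $e$ and each $1\le i\le m(e)$. In all it has $d_k\le1+3m_k$ coordinates. Let $V_v$ be the group of binary vectors indexed by them.

Put $L_k=d_k+m_k$. Give $v$ an array with $m_k2^{L_k}$ *rows*. Each row consists of *cells* indexed by $V_v$, and each cell consists of $L_k$ sites.

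The total number $n_k$ of sites in this array is bounded by a polynomial in $k$. Choose $k_0\ge2$ so that $\sum_{k\ge k_0}n_k2^{-k}<1/2$. Place the array of each node on the first $n_k$ sites of its interval that are not used at lower levels. The sites that are never used have density more than $1/2$.

Let $Y$ be a fair-coin process independent of $\omega$. A cell is *on* if $Y=1$ at all its sites, and *off* otherwise. To *query* a family of cells is to ask whether they are all off. We make the following queries level by level, treating each node and then the edges to its children.

**Row queries.** Query the rows of $v$ in order until the answer is no. That row is the *active row*. If there is none, declare all edges at $v$ closed.

For a condition $C$ on $z\in V_v$, let $[C]_v$ be the family of cells of the active row whose indices violate $C$. Call $v$ *clean* if its active row has exactly one cell on. In that case let $z^v$ be the index of this cell, and call $z^v_*$ the *spin* of $v$. At a clean node, the query $[C]_v$ is answered yes exactly when $z^v$ satisfies $C$.

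**Key queries.** Let $e=\{u,v\}$ be an edge whose endpoints both have active rows. For each $i\le m(e)$, query the two families
$$[z_{e,i}=0]_u\cup[z_{e,i}=1]_v,\qquad [z_{e,i}=1]_u\cup[z_{e,i}=0]_v .$$
The edge is *open* if both answers are no for some $i$, and *closed* otherwise. The least such $i$ is its *key*.

**Spin queries.** If $e$ is open with key $i$, query $[z_*=z_{e,i}]_u$ and $[z_*=z_{e,i}]_v$.

If $u,v$ are clean and $e$ is open with key $i$, then $z^u_{e,i}=z^v_{e,i}$. The answers therefore determine the sum of the two spins modulo 2.

A node of level $k$ has no active row with probability at most $e^{-m_k}$. Its active row has a second cell on with probability at most $2^{d_k-L_k}=2^{-m_k}$. Given that both endpoints of $e$ are clean, their indices are independent and uniform, so $e$ is closed with probability $2^{-m(e)}$. All these bounds are summable in $k$.

Let $v_k$ be the level-$k$ node containing 0. By the Borel–Cantelli lemma, almost surely
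$$v_k\text{ is clean and }\{v_k,v_{k+1}\}\text{ is open, for all large }k.\tag{4}$$

Finally, let $W$ be an independent i.i.d. process, uniform on $\{1,\dots,N\}$. Call a cell *revealed* if it belongs to a query answered yes. Set
$$X_n=\begin{cases}0&\text{if }n\text{ lies in a revealed cell and }Y_n=0,\\ W_n&\text{otherwise.}\end{cases}$$

Then $X\ge Y$. The process $X$ is ergodic, being a factor of the product of an odometer and a Bernoulli shift. It equals $W$ on the unused sites, so its entropy is at least $\frac12\log N$.

### 6.2 The answers are forced

Suppose $Z=\phi(X)\le X$ is a fair-coin process, where $\phi$ is a factor map. The only stationary coupling of a Bernoulli shift with a zero-entropy system is the product [7]. So, conditionally on $\omega$, both $Y$ and $Z$ are fair-coin processes.

We claim that the query procedure gives the same answers on $Z$ as on $Y$, almost surely. Fix $\omega$, and use induction on the finitely many queries in the subtree below a given node.

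Suppose a given history of answers occurs for $Y$ exactly when it occurs for $Z$, up to null sets. If the next answer for $Y$ is yes, then $X$ vanishes at every zero of $Y$ in the queried cells. So does $Z$, and hence the answer for $Z$ is also yes. The events "this history, followed by yes" for $Y$ and for $Z$ are therefore nested. They have equal probability, so they coincide. This proves the claim.

Now (4) holds for both $Y$ and $Z$, and the answers determine the sums of adjacent spins. It follows that
$$\Delta=\operatorname{spin}_Y(v_k)+\operatorname{spin}_Z(v_k)\pmod 2$$
does not depend on $k$ for large $k$. This eventual value is a function of $(\omega,Y,W)$. It is shift-invariant, because 0 and 1 almost surely lie in the same node at all large levels. By ergodicity, $\Delta$ is almost surely constant.

### 6.3 A symmetry that changes Δ

Fix $\omega$ and $K$, and consider only the queries up to level $K$. Let $\mathcal C_K$ be the set of nodes of level at most $K$ that have an active row and are joined to level $K$ by a path of open edges.

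For $v\in\mathcal C_K$, define $t_v\in V_v$ as follows. It equals 1 at the coordinate $*$, and at $(e,i)$ for each open edge $e$ at $v$ with key $i$. It equals 0 elsewhere. Permute the cells of the active row of each $v\in\mathcal C_K$ by $z\mapsto z+t_v$.

This permutation exchanges the two key queries at the key of each open edge in $\mathcal C_K$. Both were answered no. It preserves every other queried family. In particular, it preserves the set of cells revealed so far.

Let $\iota_KY$ be obtained by moving the contents of the *unrevealed* cells according to this permutation, and leaving everything else fixed. Revealed cells are all off, so the on/off pattern is moved by the full permutation. Hence all answers up to level $K$ are unchanged.

Within a level-$K$ interval, consider the set of configurations with any given answers. On this set, $\iota_K$ acts as a fixed involutive permutation of sites, and it preserves the set. Therefore $\iota_K$ preserves the fair-coin measure. It flips the spin of every clean node in $\mathcal C_K$. For each fixed $n$, it leaves $X_n$ unchanged once $K$ is large.

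As $K$ increases, a given node can leave $\mathcal C_K$ but cannot re-enter it. Its keys and revealed cells are eventually fixed. So $\iota_KY$ is eventually constant at every site.

The limit $\iota Y$ is again a fair-coin process independent of $(\omega,W)$. Each $X_n$ depends on only finitely many coordinates of $Y$. Hence replacing $Y$ by $\iota Y$ leaves $X$ unchanged, and so it leaves $Z=\phi(X)$ unchanged. By (4), it flips $\operatorname{spin}_Y(v_k)$ for all large $k$. Therefore
$$\Delta(\omega,\iota Y,W)=\Delta(\omega,Y,W)+1\pmod 2$$
almost surely. This contradicts the constancy of $\Delta$. Since $N$ is arbitrary, Theorem 4 follows. ∎

## 7. What remains open

We prove no tail bound for the isomorphism in Theorem 2(b). We also do not show that the isomorphisms in Theorems 1(b) and 2(b) can be unilateral. At equal entropy, Theorem 1(a) gives only a unilateral factor map.
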